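\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb P}
\newcommand{\X}{\mathscr X}
\newcommand{\Y}{\mathscr Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\an}{\mathrm{an}}
\newcommand{\hyb}{\mathrm{hyb}}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\title{Hybrid asymptotics of Kähler-Einstein measures at all scales}
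\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We compute the leading term of the Kähler-Einstein measures of a degeneration of canonically polarized manifolds along every part of the essential skeleton, with no assumption on the singularities of the stable limit. Over a log canonical center of codimension $k$ the mass has order $\lvert\log|t|\rvert^{-k}$, and the rescaled limit solves a non-archimedean Kähler-Einstein equation. We also determine the Kähler-Einstein potentials up to a uniformly bounded error.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $X\to\Delta^*$ be a projective meromorphic degeneration of $n$-dimensional canonically polarized manifolds. Let $\omega_t\in c_1(K_{X_t})$ be the Kähler-Einstein metric, and put $\mu_t=\omega_t^n$ and $L=\log|t|^{-2}$. We assume that $X$ has semi-stable reduction, which is harmless (Remark \ref{basechange}), and we write $\X$ for its canonical model.

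Pille-Schneider \cite{PS1} proved that on the hybrid space $X^\hyb=X\sqcup X^\an$ of Boucksom-Jonsson \cite{BJ}, the measures $\mu_t$ converge to $\sum_D(K_\X^n\cdot D)\delta_{v_D}$, where $D$ runs over the components of $\X_0$. He later obtained hybrid continuity of the potentials \cite{PS2}, using Song's estimates \cite{So}.

These limits only see the region where $\omega_t$ does not collapse, and they give zero mass to the rest of the essential skeleton $\Sk(X)$. The collapsing region has been described in special cases: for toroidal degenerations by Ruan \cite{Ru} and Zhang \cite{Zh}, and for certain surfaces acquiring a cone over an elliptic curve by Fu-Hein-Jiang \cite{FHJ}. A tropical description of general log canonical cusps is suggested in \cite{Sp}. For Calabi-Yau degenerations, Y.~Li \cite{Li} has identified the limit of the potentials with the solution of a non-archimedean Monge-Ampère equation.

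Our purpose is to find the asymptotics of $\mu_t$ on the whole skeleton, for an arbitrary stable limit. By a \emph{center} we mean a log canonical center $Z$ of $(\X,\X_0)$. Let $U_Z\subset X^\an$ be the set of semi-valuations centered at the generic point of $Z$, and set
$$\Sk_Z=\Sk(X)\cap U_Z,\qquad k_Z=n-\dim Z,\qquad d_Z=\dim\Sk_Z .$$
The sets $\Sk_Z$ partition $\Sk(X)$, and each carries a Lebesgue measure $\lambda_Z$. The space $U_Z$ carries a Monge-Ampère operator $\MA_Z$ of degree $k_Z$ (section 1.2). Put
$$V_j=\bigcup_{k_Z\ge j}Z,\qquad W_j=\bigcup_{d_Z\ge j}Z,$$
and let $\cV$ be the list $(V_1,\dots,V_n,W_1,\dots,W_n)$, with repetitions. For $x\in U_Z$ let
$$\Phi_Z(x)=-\sum_{V\in\cV,\ V\supset Z}\log v_x(I_V),$$
where $I_V$ is the ideal of $V$. This is a non-negative exhaustion function of $U_Z$.

\begin{theoA}
For every center $Z$ with $k_Z\ge1$ there is a unique continuous psh function $u_Z$ on $U_Z$ such that
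$$\MA_Z(u_Z)=e^{u_Z}\lambda_Z,\qquad u_Z=\Phi_Z+O(1).$$
For $1\le k\le n$ we have, as $t\to0$,
$$L^k\mu_t\longrightarrow\binom nk\sum_{k_Z=k}(K_\X^{n-k}\cdot Z)\,\MA_Z(u_Z)$$
weakly on the open set $X^\hyb\setminus\bigcup_{k_Z<k}\Sk_Z$. A compact subset of $X^\hyb\setminus\Sk(X)$ has $\mu_t$-mass $O(|t|^c)$ for some $c>0$.
\end{theoA}

The theorem of \cite{PS1} is the case $k=0$ of this formula, where $U_Z$ is a point. For a family of curves, the limit of $L\mu_t$ on the edge $(0,1)$ attached to a node $z_0z_1=t$ is $2\pi^2dx/\sin^2(\pi x)$, in agreement with the classical shape of hyperbolic collars.

Theorem A will be deduced from a pointwise estimate. Let $\nu_t$ be the volume form on $X_t$ defined by a smooth Hermitian metric on $K_{\X/\Delta}$. For a closed subvariety $V\subset\X_0$, let $\ell_V$ be a function comparable to $1+\lvert\log\dist(\cdot,V)\rvert$, with $\ell_\emptyset$ constant.

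\begin{theoB}
Uniformly on $X_t$ and for $t$ near $0$,
$$\mu_t\asymp\frac{\nu_t}{\prod_{j=1}^n\ell_{V_j}\,\ell_{W_j}}.$$
Moreover $\mu_t\{\ell_{V_j}\ge R_j\text{ for all }j\}\lesssim(R_1\cdots R_n)^{-1}$ for all $R_1,\dots,R_n\ge1$.
\end{theoB}

Di Nezza-Guedj-Guenancia \cite{DGG} bounded the Kähler-Einstein potential of a stable variety from below by $-(n+\nu+\eps)\log(-\log|s|)-C_\eps$, where $s$ vanishes on the non-klt locus and $\nu\le n$ is a combinatorial invariant. They also proved bounds of this type in families. Tang \cite{Ta} replaced the loss $\eps$ by iterated logarithms. He obtained an upper bound, in general not of the same order, for varieties with suitable log crepant resolutions. Theorem B gives matching bounds with no loss, on the family and hence on its stable limit (Corollary \ref{stable}).

The paper is organized as follows. Section 1 describes the pieces $\Sk_Z$ and the operators $\MA_Z$, and section 2 fixes the metric set-up. In section 3 we deduce Theorem A from Theorem B by passing to the limit in the comparison principle, and we then prove Theorem B. Section 4 contains applications and examples.

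\subsubsection*{Conventions and notation}
We set $dd^c=\frac i{2\pi}\partial\bar\partial$ and normalize valuations by $v_x(t)=1$. We shrink $\Delta$ freely. Constants, including those implicit in $\lesssim$ and $\asymp$, do not depend on $t$. Weak convergence is tested on compactly supported continuous functions.

\section{Non-archimedean geometry}
\subsection{Skeleta and log canonical centers}
There is a minimal dlt model $\X_{\min}\to\X$ with reduced central fiber \cite{KNX}. Take a projective log resolution of $\X_{\min}$ which is an isomorphism over its snc locus, and let $p:\Y\to\X$ be the composite map. Write
$$\Y_0=\sum b_iE_i,\qquad K_\Y+\sum E_i=p^*(K_\X+\X_0)+\sum a_iE_i .$$
Then $a_i\ge0$. We call $E_i$ \emph{essential} if $a_i=0$, and in that case $b_i=1$. An \emph{essential stratum} is a connected component $S$ of an intersection of essential components. The corresponding open faces $\sigma_S$ of the dual complex partition $\Sk(X)$ \cite{NX}, and the centers are the images $p(S)$.

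A \emph{source} of $Z$ is an essential stratum $S$ with $p(S)=Z$ and of the least possible dimension, namely $n-d_Z$. The measure $\lambda_Z$ is $dx=dx_1\cdots dx_{d_Z}$ on the face $\sigma_S=\{x_i>0,\ \sum_{i=0}^{d_Z}x_i=1\}$ of each source, and zero elsewhere.

\begin{prop}[{Kollár \cite[Thm.~10, Prop.~14]{Ko}}]\label{kollar}
(i) Every $\xi\in\X_0$ lies in a smallest center $Z_\xi$. Every essential stratum $S$ meeting $p^{-1}(\xi)$ has dimension at least $n-d_{Z_\xi}$, and each connected component of $S\cap p^{-1}(\xi)$ meets a source of $Z_\xi$ contained in $S$.

(ii) A smooth metric on $K_\X$ induces, by Poincaré residue, a measure on each source $S$ of $Z$. Over a dense Zariski open subset of $Z$, this measure is equally distributed among the connected components of the fibers of $S\to Z$, and its image in $Z$ does not depend on $S$.
\end{prop}

The quoted results are applied to $\X_{\min}$ over an étale neighbourhood in $\X$ which separates the connected components in question. They pass to $\Y$ because its essential strata map birationally onto the strata of $\X_{\min}$, which are normal. Kollár works with algebraic varieties, but the statement only involves the central fibers and the residues along them. These are unchanged if we spread out our models over a smooth $\C[t]$-algebra, by Néron desingularization, and restrict to an algebraic curve through the same point, transverse to $\{t=0\}$.

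By (i), an intersection of centers is a union of centers. The set $W_i$ is the union of the images of the essential strata of dimension at most $n-i$; in particular $W_0=\X_0$ and $W_i\subset V_i$. Part (i) therefore also gives the following.

\begin{cor}\label{flag}
Let $S$ be $\Y$ or an essential stratum, of dimension $n-i+1$. If $V$ is a union of centers and $p(S)\not\subset V$, then $p(S)\cap V\subset W_i$. If $\xi\in W_i$, every connected component of $S\cap p^{-1}(\xi)$ meets an essential stratum of codimension one in $S$.
\end{cor}

\subsection{The Monge-Ampère operator transverse to a center}
Let $Z$ be a center with generic point $\eta$, and put $m=\dim Z$, $k=k_Z\ge1$. A \emph{Fubini-Study function} on $U_Z$ is a function $v=N^{-1}\log\max_i|f_i|$, where the $f_i\in\mathcal O_{\X,\eta}[1/t]$ are finite in number and include a power of $t$. On a high enough snc model, the $f_i$ generate $\mathcal O(ND)$ above $\eta$, for a vertical $\mathbb Q$-divisor $D$. We set
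$$\MA_Z(v)=\sum_Eb_E\,(D^k\cdot E_y)\,\delta_{v_E}.$$
Here $E$ runs over the components of the central fiber with image $Z$, $b_E$ is the multiplicity of $E$, and $E_y$ is a general fiber of $E\to Z$. A function on $U_Z$ is \emph{continuous psh} if on every compact set it is a uniform limit of Fubini-Study functions. An example is $\Phi_Z$, which is a convex increasing function of the $\log|I_V|$.

These notions fit into the global theory of \cite{BFJ1,BFJ2}. Let $G:\X\dashrightarrow\C^m$ be a general linear projection. Its generic fiber gives a smooth projective variety $X'$ of dimension $k$ over $\C(y_1,\dots,y_m)((t))$, with a model on which $\eta$ is a closed point. The set $U_Z$ is the open subset of $X'^{\,\an}$ reducing to this point. Let $\vartheta$ be the curvature of the model metric defined by $K_\X$; this metric is trivial on $U_Z$.

Semi-positivity of model metrics is a local property \cite{GM}, so psh functions can be glued by taking maxima. Gluing with $N\log|I_Z|+c$ shows that, on any compact subset of $U_Z$, a continuous psh function agrees with a continuous $A\vartheta$-psh function on $X'^{\,\an}$ for some integer $A$. Conversely such global functions restrict to continuous psh functions. The operator $\MA_Z$ is the restriction to $U_Z$ of $(A\vartheta+dd^c\cdot)^k/\deg(G|_Z)$, and we use the same notation for this global operator. In particular it extends to continuous psh functions and is continuous under uniform limits.

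We will use the \emph{comparison and domination principles} of \cite{BFJ1}: for continuous $A\vartheta$-psh functions $v,w$,
$$\int_{\{w<v\}}\MA_Z(v)\le\int_{\{w<v\}}\MA_Z(w),$$
and the right-hand side is positive unless $\{w<v\}$ is empty. Put $\Omega_T=\{\Phi_Z<T\}$ and $\overline\Omega_T=\{\Phi_Z\le T\}$, as subsets of $U_Z$. Both principles hold inside $\Omega_T$ if $v\le w$ on $\{\Phi_Z=T\}$. To see this, replace $v$ by $\max(v-\eps,w)$ in $\Omega_T$ and by $w$ outside.

\begin{lem}\label{solve}
Let $\sigma\ne0$ be a positive Radon measure on the dual complex $\Sigma$ of an snc model of $X'$. For every $A\ge1$, the equation $\MA_Z(w)=e^w\sigma$ has a continuous $A\vartheta$-psh solution.
\end{lem}
\begin{proof}
For $f\in C^0(\Sigma)$, by \cite[Thm.~A]{BFJ1} and \cite[Thm.~D]{BGJKM} there is a unique continuous $A\vartheta$-psh function $\varphi_f$ with $\sup\varphi_f=0$ and with $\MA_Z(\varphi_f)$ proportional to $e^f\sigma$. The map $f\mapsto\varphi_f|_\Sigma$ has relatively compact image by \cite{BFJ2}. It is continuous, because $\varphi_f$ is the unique normalized maximizer of the variational problem in \cite{BFJ1} and the energy is upper semi-continuous. Schauder's theorem gives a fixed point, which solves the equation after adding a constant.
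\end{proof}

\section{Metric and algebraic set-up}
Embed $\X$ in a product of a projective space with $\Delta$ by a multiple of $K_{\X/\Delta}$. We give $K_{\X/\Delta}$ the Fubini-Study metric, with curvature $\theta$ and associated volume forms $\nu_t$. The Kähler-Einstein equation reads
$$\mu_t=(\theta+dd^c\psi_t)^n=e^{\psi_t}\nu_t .$$
By Schumacher \cite{Sch}, the function $\psi=(\psi_t)$ is $\theta$-psh on the total space $X$. The mass of $\mu_t$ is constant, so the mean value inequality bounds $\psi$ from above near the smooth points of $\X_0$. As $\X$ is normal, $\psi$ extends to a $\theta$-psh function on $\X$, which is bounded above.

For $V\subset\X_0$ we take $\ell_V=A_0-\log\sum|s_\alpha|^2$, where the $s_\alpha$ are pluricanonical sections generating $I_V$, with $\sum|s_\alpha|^2\le1$. We take $\ell_\emptyset=A_0$. The constant $A_0\ge1$ is so large that $-\ell_V/A_0$ is $\frac1{4n}\theta$-psh for all $V\in\cV$. The \L ojasiewicz inequalities give
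$$\ell_V\asymp1+\lvert\log\dist(\cdot,V)\rvert,\qquad \ell_{V\cap V'}\asymp\min(\ell_V,\ell_{V'}),\qquad \ell_V\lesssim L .$$
The function $\ell_V/L$ extends continuously to $X^\hyb$ by $x\mapsto v_x(I_V)$. The first part of Theorem B says that
$$\psi=\Phi+O(1),\qquad\text{where }\Phi=-\sum_{V\in\cV}\log\ell_V .$$

Consider a chart of $\Y$ in which $t=\prod_{i=0}^nz_i^{b_i}$ and $b_0>0$. Put $\tau_i=-\log|z_i|^2$, and set $a_i=1$ when $b_i=0$. Then
\begin{equation}\label{local}
\nu_t\asymp e^{-\sum_{i=0}^na_i\tau_i}\prod_{i=1}^n\Big|\frac{dz_i}{z_i}\Big|^2 .
\end{equation}
Fix a center $Z$. Over the complement of the centers not containing $Z$, the essential strata of least dimension are the sources of $Z$. The local computation of \cite[\S3]{BJ} shows that over this open set
\begin{equation}\label{BJ}
L^{-d_Z}\nu_t\longrightarrow\sum_{S\text{ source of }Z}\nu_S\otimes dx|_{\sigma_S}\qquad\text{weakly in }\Y\times X^\hyb .
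\end{equation}
Here $X$ is embedded diagonally, and $\nu_S$ is the residue measure, up to a factor depending only on $d_Z$.

\section{Convergence of measures}
\subsection{Proof of Theorem A}
In this subsection we assume Theorem B. Fix a center $Z$, with $k=k_Z\ge1$, $m=n-k$ and $d=d_Z$.

Choose a section $s$ of some $NK_\X$, not identically zero on $Z$, and put $\X^\circ=\{s\ne0\}$ and $Z^\circ=Z\cap\X^\circ$. We arrange that $\X^\circ$ meets only the centers containing $Z$, that $G$ is regular on $\X^\circ$ and étale on $Z^\circ$, and that all strata of $\Y_0$ lying over $Z$ are smooth over $Z^\circ$. Then $G$ induces a holomorphic retraction $\pi$ of a neighbourhood of $Z^\circ$ onto $Z^\circ$. Put
$$\rho=-N^{-1}\log|s|^2,\qquad u_t=\psi_t+\rho+(k+d)\log L,\qquad\lambda_t=L^{-d}e^{-\rho}\nu_t .$$
The function $u_t$ is psh on $X_t\cap\X^\circ$, and $L^k\mu_t=L^k(dd^cu_t)^n=e^{u_t}\lambda_t$. By \eqref{BJ}, $\lambda_t$ tends to $\lambda=\sum_Se^{-\rho}\nu_S\otimes dx$. By Proposition \ref{kollar}, the smooth volume form $\nu_Z=e^{-\rho}p_*\nu_S$ on $Z^\circ$ does not depend on the source $S$.

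Exactly $k+d$ members of $\cV$ contain $Z$, and the others miss $\X^\circ$. Extend $\Phi_Z$ to $X^\hyb$ as $-\sum_{V\supset Z}\log(\ell_V/L)$, and put $\gamma=\rho-\sum_{V\not\supset Z}\log\ell_V$. Theorem B gives
\begin{equation}\label{C1}
|u_t-\gamma-\Phi_Z|\le C_1 .
\end{equation}

\begin{lem}\label{compact}
Every sequence $t\to0$ has a subsequence for which there is a function $u$ on $\bigsqcup_S(S\cap p^{-1}Z^\circ)\times\sigma_S$, the union being over the sources of $Z$, with the following properties.
\begin{enumerate}
\item[(i)] $u(\cdot,x)$ is constant on the connected components of the fibers of $S\to Z$.
\item[(ii)] The upper limit $u^*$ of the $u_t$ in $\Y\times X^\hyb$ satisfies $u^*\le u$ wherever $u$ is defined.
\item[(iii)] $(\mathrm{id},u_t)_*\lambda_t\to(\mathrm{id},u)_*\lambda$ weakly over $p^{-1}(\X^\circ)\times\{\Phi_Z<\infty\}$.
\end{enumerate}
\end{lem}
\begin{proof}
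Near a point of $S\cap p^{-1}Z^\circ$ write $t=z_0\cdots z_d\,h(z'')$, where $h$ is a monomial in $z''=(z_{d+1},\dots,z_n)$. Put $z_i=e^{-L\zeta_i/2}$ for $1\le i\le d$, with $\operatorname{Re}\zeta$ in a relatively compact open subset of $\sigma_S$. For small $\eps$, the function $u_t(\zeta,z'')$ is defined where $|h|^2\ge e^{-\eps L}$, and by \eqref{C1} it satisfies $|u_t|\le C$ there. For large $N'$, the function $\max(u_t+N'L^{-1}\log|h|^2,-C-1)$ therefore extends to a bounded psh function for all $z''$.

These functions are periodic in $\operatorname{Im}\zeta$ with periods tending to zero. So a subsequence converges in $L^1_{\rm loc}$ to a psh function $u(\operatorname{Re}\zeta,z'')$. Away from $\{h=0\}$, $u$ is also the limit of $u_t$, so it does not depend on the chart. A diagonal argument defines $u$ globally. Now (i) holds because the fibers are compact. Hartogs' lemma gives (ii), since $L^{-1}\log|h|^2$ tends to $0$ at points of $\sigma_S$. Finally (iii) follows from the $L^1_{\rm loc}$ convergence and \eqref{BJ}.
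\end{proof}

We fix such a subsequence. A continuous psh function $v$ is a \emph{subsolution} on $\Omega_T$ if $\MA_Z(v)\ge e^v\lambda_Z$ there. A smooth strictly psh function $g$ on $Z^\circ$ is a \emph{subsolution} on an open set $B\Subset Z^\circ$ if $\binom nk(dd^cg)^m\ge e^g\nu_Z$ there. \emph{Supersolutions} satisfy the reverse inequalities. By the boundary of $B\times\Omega_T$ we mean its complement in $\overline B\times\overline\Omega_T$. When $m=0$, $B$ is a point and $g$ is a number.

\begin{prop}\label{compare}
Let $g$ and $v$ be subsolutions on $B$ and $\Omega_T$, and suppose that $w=g+v$ satisfies $w<\gamma+\Phi_Z-C_1$ on the boundary of $B\times\Omega_T$. Then $w\le u$ $\lambda$-almost everywhere over $B\times\Omega_T$, and $w\le\gamma+\Phi_Z+C_1$ on all of $B\times\Omega_T$.

If $g$ and $v$ are supersolutions and $w>\gamma+\Phi_Z+C_1$ on the boundary, then $w\ge u$ $\lambda$-almost everywhere over $B\times\Omega_T$.
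\end{prop}
\begin{proof}
We begin with subsolutions. Let $v'=N_1^{-1}\log\max|f_i|$ be a Fubini-Study function, so close to $v$ on $\overline\Omega_T$ that the boundary inequality persists. Clearing denominators, we may assume that the $f_i$ are regular on $\X^\circ\setminus\X_0$.

Consider the compact set of pairs $(y,x)$ with $y\in\overline B$, $x$ centered in $\X^\circ$, $\Phi_Z(x)\le T$, and either $y\in\partial B$ or $\Phi_Z(x)=T$. The boundary inequality for $g+v'$ may fail on a compact part of this set, but there every $x$ is centered in a proper subvariety of $Z$. By compactness there is a regular function $Q$ on $\X^\circ$, not identically zero on $Z$, with $|Q|<1$ on that part. Adding $N_2\log|Q|$ to $v'$, with $N_2$ large, restores the inequality and does not change $v'$ on $U_Z$. Put
$$w_t=g\circ\pi+\frac1{N_1L}\log\sum|f_i|^2+\frac{N_2}L\log|Q|^2\quad\text{on }D_t=X_t\cap\{\pi\in B,\ \Phi_Z<T\}.$$
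By \eqref{C1} and hybrid continuity, $w_t<u_t$ on $\partial D_t$ for small $t$. The same holds near $\{Q=0\}$. For $a>0$ the complex comparison principle gives
\begin{equation}\label{BT}
\int_{D_t\cap\{u_t<w_t-a\}}L^k(dd^cw_t)^n\le\int_{D_t\cap\{u_t<w_t-a\}}e^{u_t}\lambda_t .
\end{equation}

On an snc model dominating $\Y$ and principalizing $(f_i)$, the form $\beta=N_1^{-1}dd^c\log\sum|f_i|^2$ extends smoothly across the central fiber. Away from $\{Q=0\}$,
$$L^k(dd^cw_t)^n=\binom nk(\pi^*dd^cg)^m\wedge\beta^k+O(1/L),$$
because $(\pi^*dd^cg)^{m+1}=0$. The restrictions of a smooth form to $X_t$ converge to a measure which does not charge the intersections of components of the central fiber. So, as in \cite[Thm.~B]{PS1}, our measures converge in $\Y\times X^\hyb$, over $\{\Phi_Z<\infty\}$, to
$$\fm_{v'}=\binom nk\sum_Eb_E\,\big((\pi^*dd^cg)^m\wedge\beta^k\big)\big|_E\otimes\delta_{v_E}.$$
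Only the components $E$ with image $Z$ contribute. The image of $\fm_{v'}$ in $Z^\circ\times U_Z$ is $\binom nk(dd^cg)^m\otimes\MA_Z(v')$. Monodromy permutes the components of $E_y$ transitively. Hence, on the open set of valuations centered in a given source $S$, the measure $\fm_{v'}$ is equally distributed among the connected components of the fibers of $S\to Z$. This open set contains $\sigma_S$.

Let $\fm$ be a cluster value of $\fm_{v'}$ over $\overline B\times\overline\Omega_T$ as $v'\to v$. Over $B\times\Omega_T$ it has the same two properties, with $v$ in place of $v'$. In \eqref{BT} let first $t\to0$ and then $v'\to v$. Since $u^*$ is upper semi-continuous, Lemma \ref{compact} and Proposition \ref{kollar}(ii) give
$$\int_{\{u<w-a\}}e^w\lambda\le\fm\{u^*<w-a\}\le\int_{\{u\le w-a\}}e^u\lambda\le e^{-a}\int_{\{u\le w-a\}}e^w\lambda ,$$
all sets being taken over $B\times\Omega_T$. For all but countably many $a$ the set $\{u=w-a\}$ is $\lambda$-null, and then every term vanishes. Thus $w\le u$ almost everywhere.

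It also follows, by \eqref{C1}, that the open set $\{w>\gamma+\Phi_Z+C_1\}$ is null for $(dd^cg)^m\otimes\MA_Z(v)$. If it were not empty, it would contain a point $(y,x)$ with $x$ divisorial. An ample model provides a continuous psh function $v''\le0$ whose measure charges $x$. Applying the above to $v+\eps v''$, with $\eps$ small, gives a contradiction.

For supersolutions we subtract $N_2\log|Q|$ and exchange the roles of $u_t$ and $w_t$ in \eqref{BT}. Now $\MA_Z(v)\le e^v\lambda_Z$, so over $B\times\Omega_T$ the measure $\fm$ is carried by the domain of $u$. We obtain
$$e^a\int_{\{w+a<u\}}e^w\lambda\le\int_{\{w+a<u\}}e^u\lambda\le\fm\{w+a\le u^*\}\le\int_{\{w+a\le u\}}e^w\lambda ,$$
and we conclude in the same way.
\end{proof}

This transfers Theorem B to the non-archimedean side.

\begin{lem}\label{barrier}
There is $C_2$ such that the following holds for all $T$ and all $a\ge0$. A subsolution $v$ on $\Omega_T$ with $v\le T+a$ on $\{\Phi_Z=T\}$ satisfies $v\le\Phi_Z+a+C_2$ on $\overline\Omega_T$. A supersolution with $v\ge T-a$ on $\{\Phi_Z=T\}$ satisfies $v\ge\Phi_Z-a-C_2$ on $\overline\Omega_T$.
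\end{lem}
\begin{proof}
At infinity in $Z^\circ$ we have $\rho\to+\infty$ and $\gamma=\rho+O(\log\rho)$. Fix $y_0\in Z^\circ$. Choose $B\ni y_0$ so large that $\rho/2-\gamma<(\rho/2-\gamma)(y_0)-2C_1-1$ on $\partial B$. For large $C$, the function $g=\rho/2-C$ is a subsolution on $B$, and $g<\gamma-C_1$ on $\overline B$. Put
$$b=(\gamma-g)(y_0)+C_1,\qquad M=\max_{\overline\Omega_T}(v-\Phi_Z),\qquad c=\max(a,M-b-1).$$
Proposition \ref{compare} applies to $g+v-c$. At $y_0$ it gives $M\le b+c$, whence $M\le a+b$.

For a supersolution use $g=2\rho+C$ and $M=\max(\Phi_Z-v)$ symmetrically. We first get $\Phi_Z-v\le b+c$ on the support of $\lambda_Z$ in $\Omega_T$. The domination principle extends this to $\overline\Omega_T$, since $\Phi_Z$ is psh.
\end{proof}

\begin{prop}
The function $u_Z$ of Theorem A exists and is unique.
\end{prop}
\begin{proof}
Fix an integer $N\ge C_2+4$, and let $T$ be a large integer. Choose a model function $\phi$ on $X'^{\,\an}$, with $N\phi$ $A\vartheta$-psh for some $A$, such that $-1/N\le\phi-(\Phi_Z-T-2)<0$ on $\overline\Omega_{T+2}$. Put
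$$h=T+N\max(\phi,0),\qquad h'=\tfrac12(h+T+N\phi).$$
Then $h'\le h$ and $\MA_Z(h')\ge2^{-k}\MA_Z(h)$, while $\MA_Z(h)$ vanishes on $\Omega_{T+2}$. By Lemma \ref{solve} we can solve
$$\MA_Z(w_T)=e^{w_T}\big(\mathbf 1_{\Omega_T}\lambda_Z+e^{-h}\MA_Z(h)\big).$$
Comparison gives $w_T\le h$. So $w_T\le\Phi_Z+C_2$ on $\overline\Omega_T$ by Lemma \ref{barrier}.

Let $M=\max(0,\sup(h'-w_T))$. As $w_T$ is a supersolution on $\Omega_{T+2}$, Lemma \ref{barrier} gives $w_T\ge\Phi_Z-M-3-C_2$ there. On $\overline\Omega_T$ we have $h'\le\Phi_Z-N$, so the set $O=\{w_T<h'-M+1\}$ misses $\overline\Omega_T$. On $O$ we thus have $\MA_Z(w_T)\le2^ke^{1-M}\MA_Z(h')$. If $M>0$ then $O$ is not empty, and comparison and domination force $2^ke^{1-M}\ge1$. We conclude that $|w_T-\Phi_Z|\le C_3$ on $\overline\Omega_T$, with $C_3$ independent of $T$.

Now let $w,w'$ be two solutions on $\Omega_T$ within $C_3$ of $\Phi_Z$ on $\overline\Omega_T$, and let $\eps=2C_3/T\le1/2$. Since $w\ge-C_3$, the function $(1-\eps)w-\eps(C_3+2k)$ is a subsolution. It is at most $w'$ on $\{\Phi_Z=T\}$, hence on $\Omega_T$. By symmetry,
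$$|w-w'|\le\frac{2C_3}T(\Phi_Z+2C_3+2k).$$
So $w_T$ converges uniformly on compact sets to a solution $u_Z$. The same estimate gives uniqueness.
\end{proof}

We next need test functions on $Z^\circ$ with almost the right mass. Put $\kappa=\binom nk(K_\X^m\cdot Z)$.

\begin{lem}\label{base}
Let $\eps>0$, and let $B_0\Subset Z^\circ$ be open and non-empty. There is a continuous exhaustion function $\chi$ on $Z^\circ$ with the following property. For every smoothly bounded $B$ with $B_0\Subset B\Subset Z^\circ$, there are a subsolution $g^-$ and a supersolution $g^+$ on $B$ such that
$$g^-\le\gamma-\chi,\qquad g^+\ge\gamma+\chi,\qquad\int_Be^{g^-}\nu_Z\ge\kappa-\eps,\qquad\int_{B_0}e^{g^+}\nu_Z\le\kappa+\eps .$$
\end{lem}
\begin{proof}
This is clear if $m=0$. Otherwise let $\tilde Z\to Z$ be a resolution obtained by blowing up an ideal cosupported in $Z\setminus Z^\circ$. Adding to $\rho$ a small multiple of the logarithm of the norm of an equation of the exceptional divisor, we get a potential $\rho_1=O(1+|\rho|)$ on $Z^\circ$ for a Kähler form on $\tilde Z$. For small $\delta$, the functions $\rho^\pm=(1\pm\delta)\rho+\delta^2\rho_1$ are potentials of Kähler forms $\omega^\pm$ on $\tilde Z$. They satisfy $\pm(\rho^\pm-\gamma)\to+\infty$ at infinity, and $\binom nk\int(\omega^\pm)^m$ is within $\eps/2$ of $\kappa$.

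By the Aubin-Yau theorem we can solve $\binom nk(\omega^\pm+dd^ch^\pm)^m=e^{h^\pm}\Lambda^\pm$ for any smooth volume forms $\Lambda^\pm$ on $\tilde Z$. We put $g^\pm=\rho^\pm+h^\pm$.

Take $\Lambda^+\le e^{\rho^+}\nu_Z$ on $B$, with equality on $B_0$, and with $\Lambda^+\le C(\omega^+)^m$ everywhere for some $C$ independent of $B$. The maximum principle bounds $h^+$ from below independently of $B$.

Take $\Lambda^-=e^{\rho^-}\nu_Z$ on $B$. Then $\int_{B_0}e^{h^-}\Lambda^-$ is bounded, so compactness of $\omega^-$-psh functions bounds $h^-$ from above, independently of $B$ and $\Lambda^-$. It remains to choose $\Lambda^-$ with very small mass outside $B$.
\end{proof}

\begin{proof}[End of the proof of Theorem A]
For a suitable $C$ and small $\eps$, the function $v^-=(1-\eps)u_Z-C\eps$ is a subsolution on $U_Z$, and $v^+=(1+\eps)u_Z+C\eps$ is a supersolution. The functions $\pm(v^\pm-\Phi_Z)$ are exhaustions. So, with $g^\pm$ as in Lemma \ref{base}, Proposition \ref{compare} applies once $B$ and $T$ are large. It gives
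$$g^-+v^-\le u\le g^++v^+\qquad\text{almost everywhere over }B\times\Omega_T .$$
Integrate the exponentials over a source $S$, then let $\eps\to0$ and let $B_0$ exhaust $Z^\circ$. We find
$$\int_Se^{u(\cdot,x)-\rho}\,\nu_S=\kappa\,e^{u_Z(x)}\qquad\text{for almost every }x\in\sigma_S .$$
By Lemma \ref{compact}(iii), $L^k\mu_t$ converges over $p^{-1}(\X^\circ)\times\{\Phi_Z<\infty\}$, along our subsequence, to a measure whose image in $X^\an$ is $\kappa\MA_Z(u_Z)$. We may use the same subsequence for all centers with $k_Z=k$. It remains to show that no mass is lost.

A compact subset of $X^\hyb\setminus\Sk(X)$ is contained, for small $t$, in $\{\sum a_i\tau_i\ge\eps L\}$ on a high enough snc model. Indeed $\Sk(X)$ is the common zero set of the log discrepancy functions of the snc models, which increase with the model \cite[\S5]{BJ}. Since $\mu_t\lesssim\nu_t$, formula \eqref{local} on that model gives the bound $O(|t|^c)$.

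The set $\bigcup_{k_Z<k}\Sk_Z$ is the zero set of $v_x(I_{V_k})$ in $\Sk(X)$. So we may assume that the test function is supported in $\{\ell_{V_k}\ge\eps L\}$. By the second part of Theorem B, the part of this set where $\ell_{V_{k+1}}\ge R$ has $L^k\mu_t$-mass $O(1/R)$. The remaining part accumulates on the disjoint compact sets $Z\cap\{\ell_{V_{k+1}}\le R\}$ with $k_Z=k$. Near such a set it satisfies $L^k\mu_t\lesssim L^{-d_Z}\nu_t$. By \eqref{BJ}, no mass accumulates over $Z\setminus Z^\circ$. This proves the convergence along the subsequence, and the limit does not depend on the subsequence.
\end{proof}

\subsection{Proof of Theorem B: the lower bound}
We use one auxiliary Monge-Ampère equation for each choice of scales $(R_V)_{V\in\cV}$. This is what avoids a loss in the exponents.

\begin{lem}\label{subsol}
Let $R_V\ge A_0$ for $V\in\cV$, and let $\Omega=X_t\cap\{\ell_V\le2R_V\text{ for all }V\}$. There is a $\theta$-psh function $w$ on $X_t$ with $-1\le w\le0$ such that $(\theta+dd^cw)^n\ge c\prod_VR_V^{-1}\,\nu_t$ on $\Omega$. The constant $c>0$ is independent of $t$ and of the $R_V$.
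\end{lem}
\begin{proof}
\emph{Step 1: reduction to a sector.} Cover $\Y_0$ by finitely many polydiscs $\{|z_i|<\eps_0\}$, whose coordinates are as in \eqref{local} and are defined near the closed unit polydisc. The radius $\eps_0$ may be taken as small as we wish, depending on the chart. Divide each polydisc into sectors, according to the order of those $\tau_i$ for which $b_i>0$. By averaging the resulting functions $w$, it suffices to treat the intersection $P$ of $\Omega$ with one sector, say $\tau_0\ge\tau_1\ge\cdots$, the coordinates with $b_i=0$ being numbered last.

Let $e$ be the first index with $a_e>0$, or $e=n+1$ if there is none. For $i<e$, let $S_i$ be the essential stratum given locally by $z_0=\dots=z_i=0$. If $p(S_i)\subset V$, then $\tau_i\lesssim\ell_V\lesssim R_V$ on $P$. For $1\le i<e$ put $\varrho_i=\min\{R_V:p(S_i)\subset V\}$, so that $\varrho_i\le R_{W_i}$. For $i\ge e$ let $\varrho_i$ be a large fixed constant. Define
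$$\sigma=\prod_{i=1}^n\varrho_i^{-1}e^{-\tau_i/\varrho_i}\Big|\frac{dz_i}{z_i}\Big|^2,$$
multiplied by a small fixed power of $|t|$ if $e=0$. Each factor has bounded mass. By \eqref{local},
\begin{equation}\label{sigma}
\nu_t\lesssim R_{W_1}\cdots R_{W_n}\,\sigma\quad\text{on }P .
\end{equation}

Let $F=(f_1,\dots,f_n)$, where $f_j=s_j/s_0$ for general linear forms $s_j$, and $s_0$ does not vanish on the chart. Then $F$ is generically finite on $X_t$, and $F_j=(f_j,\dots,f_n)$ is dominant on every center not contained in $V_j$. Write $R_j=R_{V_j}$, and let $\|\cdot\|$ be the norm of $L^{n+1}(P,\sigma)$.

\emph{Step 2: a Jacobian estimate.} Fix $j$. For $I\subset\{1,\dots,n\}$ with $n-j+1$ elements, let $J_I$ be the Jacobian of $F_j$ with respect to the vector fields $z_l\partial_l-(b_l/b_0)z_0\partial_0$, $l\in I$. These fields are tangent to $X_t$, and $J_I$ is holomorphic on the chart. We claim that for some $I$,
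\begin{equation}\label{jac}
\big\|\log|J_I|\big\|\lesssim R_j .
\end{equation}

Suppose first that $e\ge1$ and $p(S_0)\not\subset V_j$. Let $i<e$ be the largest index with $p(S_i)\not\subset V_j$. Some $J=J_I$ is not identically zero on $S_i$. In the other cases put $i=0$, take any non-zero $J_I$, and write $J_I=z_0^aJ$ with $J$ not identically zero on $\{z_0=0\}$. The factor $z_0^a$ is harmless, because $\|\tau_0\|\lesssim R_j$: either $p(S_0)\subset V_j$, or $\sigma$ contains a power of $|t|$. In all cases $\varrho_l\lesssim R_j$ for $l>i$.

Freeze $z_1,\dots,z_i$. Then $h=\log|J|-C\le0$ is a psh function of $(\log z_l)_{l>i}$, periodic in the imaginary directions, on the tube over the convex set $\{\tau_0>0,\ \tau_l>0\text{ for }l>i\}$. Its average $\bar h(\tau)$ in the imaginary directions is convex and non-positive. Over the cube $[1,3]^{n-i}$ we have $|z_0|,\dots,|z_i|<\eps_0$, so $J$ is close to its restriction to $\{z_0=\dots=z_i=0\}$. Hence, for small $\eps_0$, $\bar h\ge-C$ at the center of the cube. Convexity then gives $\bar h\ge-C(1+\sum_{l>i}\tau_l)$ everywhere.

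For non-positive psh functions, the $L^{n+1}$ norm on a unit ball is controlled by the $L^1$ norm on the doubled ball. In logarithmic coordinates, the density of $\sigma$ varies by a bounded factor on such balls. Therefore $\|h\|\lesssim1+\sum_{l>i}\varrho_l\lesssim R_j$, which proves \eqref{jac}.

\emph{Step 3: integrability.} On $(\CP^1)^n$ let $\omega_R=\sum_jR_j^{-1}\omega_j$, where $\omega_j$ is the Fubini-Study form of mass one on the $j$-th factor. We claim that $\|U\circ F\|\lesssim1$ for every $\omega_R$-psh function $U$ with $\sup U=0$.

Let $U_j$ be the supremum of $U$ over the first $j-1$ variables, and put $H_j=R_j(U_{j+1}-U_j)\ge0$. Then $-U=\sum_jH_j/R_j$. As a function of the $j$-th variable, $-H_j$ is $\omega_j$-subharmonic with supremum zero, for almost every value of the later variables. So $\int e^{H_j/2}\omega_j\wedge\dots\wedge\omega_n\le C$.

Change variables by $F_j$, freezing the $z_l$ with $l\ge1$, $l\notin I$. The image of $F_j$ is bounded, and so is the number of isolated points in its fibers. We get $\int_Pe^{H_j\circ F_j/2}|J_I|^2\sigma\le C$. Together with \eqref{jac}, this gives $\|H_j\circ F_j\|\lesssim R_j$, and the claim follows.

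\emph{Step 4: the auxiliary equation.} Let $\sigma'$ be the probability measure proportional to $F_*(\sigma|_P)+\omega_1\wedge\dots\wedge\omega_n$. For fixed $t$ its density lies in $L^q$ for some $q>1$. By \cite{Kol} there is a bounded $\omega_R$-psh function $w'$ with
$$(\omega_R+dd^cw')^n=n!\,(R_1\cdots R_n)^{-1}\sigma',\qquad\sup w'=0 .$$
By \cite[Thm.~A]{GL}, $\osc w'$ is bounded in terms only of $n$ and of an upper bound for $\int|U|^{n+1}\sigma'$ over all $U$ as in Step 3. Thus $w'$ is uniformly bounded.

The function $w'\circ F+\sum_jR_j^{-1}\log(1+|f_j|^2)+n\log|s_0|^2$ is $C\theta$-psh on $X_t$. It is uniformly bounded above, and uniformly bounded below on the chart. Its Monge-Ampère measure is $\gtrsim(R_1\cdots R_n)^{-1}\sigma$ on $P$. Take its maximum with a large negative constant, then translate and rescale. By \eqref{sigma} this gives $w$.
\end{proof}

\begin{prop}\label{lower}
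We have $\psi_t\ge\Phi-C$.
\end{prop}
\begin{proof}
Let $\psi_t-\Phi$ attain its minimum $-M$ at $\xi\in X_t$. Put $R_V=\ell_V(\xi)$, and let $\Omega$ and $w$ be as in Lemma \ref{subsol}. The function $\Phi_0=\Phi(\xi)-\sum_V(\ell_V/R_V-1)$ is $\frac12\theta$-psh. It satisfies $\Phi_0\le\Phi$, and $\Phi_0\le\Phi-\delta$ outside $\Omega$, where $\delta=1-\log2$.

Put $\varphi=\Phi_0-M+\delta+\frac\delta2w$. The set $D=\{\psi_t<\varphi\}$ is contained in $\Omega$ and contains a neighbourhood of $\xi$. On $D$ we have $\psi_t\le\Phi(\xi)+2n+1-M$. By the comparison principle,
$$c(\delta/2)^ne^{\Phi(\xi)}\nu_t(D)\le\int_D(\theta+dd^c\varphi)^n\le\mu_t(D)\le e^{\Phi(\xi)+2n+1-M}\nu_t(D).$$
Hence $M\le C$.
\end{proof}

\subsection{Proof of Theorem B: the upper bound}
The supremum $M$ of $\psi-\Phi$ may be approached near non-essential divisors, where $\nu_t$ has almost no mass. We will move such a point to a region near a deep essential stratum, losing only a constant in the value of $\psi$. That region then has mass at least of order $e^M$ times the expected one, whereas the next lemma allows only $M^n$.

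\begin{lem}\label{mass}
If $|\psi_t-\Phi|\le M$ on $X_t$, with $M\ge1$, then
$$\mu_t\{\ell_{V_j}\ge R_j\text{ for all }j\}\lesssim M^n(R_1\cdots R_n)^{-1}.$$
\end{lem}
\begin{proof}
At any point, each $\ell_{W_i}$ is comparable to one of $\ell_{V_1},\dots,\ell_{V_{n+1}}$, where $V_{n+1}=\emptyset$. Indeed, suppose $\ell_{W_i}\lesssim\ell_{V_j}$ with $V_j\neq\emptyset$; this inequality holds for $j=1$. Choose a center $Z\subset V_j$ with $\ell_Z\asymp\ell_{V_j}$ at the point. If $Z\subset W_i$, then $\ell_{W_i}\asymp\ell_{V_j}$. Otherwise $Z\cap W_i\subset V_{j+1}$, so $\ell_{W_i}\lesssim\ell_{V_{j+1}}$, and we continue.

By summing geometric series, it is thus enough to prove $\mu_t(\Omega)\lesssim M^n\prod_jR_{V_j}^{-1}$ for a dyadic region $\Omega=\{R_V\le\ell_V\le2R_V\text{ for all }V\}$, with $R_V\ge A_0$. The function $g=\max(0,\max_V(1-\ell_V/R_V))$ is $\theta$-psh and vanishes on $\Omega$. Let $M'=M+C$ with $C$ large. Consider the function equal to
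$$\max\Big(\psi_t+\sum_V\log R_V,\ M'(4g-1)\Big)$$
on $\{g<1/2\}$, and to $M'(4g-1)$ elsewhere. It is $4M'\theta$-psh, is bounded by $3M'$, and differs from $\psi_t$ by a constant near $\Omega$. So $\mu_t(\Omega)\lesssim M^n\operatorname{Cap}_\theta(\Omega)$, where $\operatorname{Cap}_\theta$ is the Monge-Ampère capacity of $X_t$.

Since $V_j$ has codimension at least $j$ in $\X_0$, we can choose successively homogeneous polynomials $s_1,\dots,s_n,s_0$ of one degree, without common zero on $\X_0$, such that $s_j$ vanishes on $V_j$ for $j\ge1$. They define finite maps $X_t\to\CP^n$ of fixed degree. The image of $\Omega$ is covered by polydiscs centered at the origins of the standard affine charts, whose radii $\delta_j\le1$ satisfy $\prod_j\log(3/\delta_j)\gtrsim\prod_jR_{V_j}$. The Bedford-Taylor capacity of such a polydisc, relative to the polydisc of radius $3$, is a constant times $\prod_j1/\log(3/\delta_j)$. Under pull-back by a finite map, relative capacity is multiplied by the degree. Since $\theta$ has uniformly bounded potentials on these preimages, $\operatorname{Cap}_\theta(\Omega)\lesssim\prod_jR_{V_j}^{-1}$.
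\end{proof}

Fix a Kähler form $\omega$ on $\Y$ induced by a projective embedding. The next two lemmas together give a Harnack inequality along the fibers of $p$, in the spirit of Izumi's theorem. The first adapts the gluing argument of \cite{BK}.

\begin{lem}\label{reg}
Let $S$ be $\Y$ or a stratum, let $O\subset S$ be open, and let $r$ exceed a fixed constant. Let $f\le0$ be quasi-psh on the $e^{-r/2}$-neighbourhood of $O$, with $dd^cf\ge-\Lambda\omega/r$. Then there are $C=C(\Lambda)$ and a continuous function $f'\le0$ on $O$ such that $dd^cf'\ge-C\omega/r$, $|f'(q)-f'(q')|\le C/r$ whenever $\dist(q,q')\le e^{-r}$, and
$$-\log(1-f(q))-C\le f'(q)\le-\log\Big(1-\sup_{B(q,e^{-r/2})}f\Big).$$
\end{lem}
\begin{proof}
In each chart of a fixed finite atlas, add to $f$ a non-positive function of size $O(\Lambda/r)$ to obtain a psh function $f_\alpha$. Let $m_\alpha(q,s)$ be the supremum of $f_\alpha$ on the coordinate ball of center $q$ and radius $e^{-s}$, for $s\ge3r/4$. It is continuous and psh in $q$. It is convex, non-increasing and non-positive in $s$, so $|\partial_sm_\alpha|\le8|m_\alpha|/r$ for $s\ge7r/8$.

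Thus $-\log(1-m_\alpha)$ is psh in $q$ and $8/r$-Lipschitz in $s$. A change of chart, or a displacement of $q$ by $e^{-r}$, is absorbed by changing $s=r$ by $O(1)$. So it changes this function by $O(1/r)$. Set
$$f'=\max_\alpha\big(-\log(1-m_\alpha(\cdot,r))+C\chi_\alpha/r\big).$$
Here the $\chi_\alpha\le0$ are fixed smooth functions, equal to $-1$ near the boundary of the chart and to $0$ on smaller charts which still cover $S$.
\end{proof}

\begin{lem}\label{curve}
Let $\Gamma\subset\Y_0$ be an irreducible projective curve of bounded degree, and let $r\ge1$. Let $f$ be continuous and $\omega$-subharmonic on $\Gamma$, with $|f(q)-f(q')|\le1$ whenever $\dist(q,q')\le e^{-r}$. Then $\osc f\lesssim r$.
\end{lem}
\begin{proof}
Integration by parts gives $\int_{\{b<f<b+1\}}df\wedge d^cf\le\deg\Gamma$ for every $b$. Let $a$ be a value of $f$, and let $\alpha(s)$ be the area of $\{|f-a|\le s\}$. Lelong's inequality gives $\alpha(1)\gtrsim e^{-2r}$.

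Complex curves are minimal in projective space. So the Michael-Simon inequality $\|h\|_{L^2}\lesssim\|\nabla h\|_{L^1}+\|h\|_{L^1}$ holds on $\Gamma$ with a uniform constant \cite{MS}. Apply it to a cut-off function of $f$ which equals $1$ on $\{|f-a|\le s\}$ and $0$ on $\{|f-a|\ge s+1\}$. With Cauchy-Schwarz we get
$$\alpha(s)\le C(\alpha(s+1)-\alpha(s))+C\alpha(s+1)^2 .$$
Hence $\alpha$ grows geometrically until it reaches $1/2C$, which happens for some $s\lesssim r$. This holds for every $a$ in the interval $f(\Gamma)$, and the total area is bounded. So this interval has length $\lesssim r$.
\end{proof}

\begin{proof}[End of the proof of Theorem B]
Let $T$ be large, and put
$$M=\sup_{0<|t|\le1/2}\Big(\psi+\sum_{V\in\cV}\log\min(\ell_V,T)\Big)<\infty .$$
It suffices to bound $M$ independently of $T$. Proposition \ref{lower} then gives the first assertion of the theorem, and Lemma \ref{mass} gives the second. Assume $M\ge1$. Choose $\xi\in X$ where the supremum is attained up to $1$, and put $R_V=\min(\ell_V(\xi),T)$, including for $V=W_0$ and $V=W_{n+1}=\emptyset$.

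\emph{Step 1: a flag of strata.} Put $S_{-1}=\Y$ and $y_{-1}=\xi$. Let $r_i=\eps_iR_{W_i}$, where the $\eps_i$ are small constants chosen successively, so that in particular $r_0\ge r_1\ge\cdots$. Fix a large constant $C_0$, and let $d\le n$ be the last index with $r_d\ge C_0$. If there is no such index, then $L$ is bounded at $\xi$, and so is $M$.

For $0\le i\le d$ we construct an essential stratum $S_i\subset S_{i-1}$ of codimension one and a point $y_i\in S_i$ with $\dist(p(y_i),\xi)\lesssim e^{-r_i}$. Given $S_{i-1}$ and $y_{i-1}$, we have $\ell_{W_i}(p(y_{i-1}))\gtrsim R_{W_i}$. By the \L ojasiewicz inequality there is $y_i'\in S_{i-1}\cap p^{-1}(W_i)$ with $\dist(y_i',y_{i-1})\le e^{-r_i}$. By Corollary \ref{flag}, the connected component $\Gamma_i$ through $y_i'$ of the fiber of $p|_{S_{i-1}}$ meets an essential stratum $S_i$ of codimension one. Take $y_i\in\Gamma_i\cap S_i$.

For $0\le i\le d+1$ and $V\in\cV$ we claim that
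\begin{equation}\label{scales}
p(S_{i-1})\not\subset V\quad\Longrightarrow\quad R_V\lesssim r_i .
\end{equation}
This is clear for $i=0$. For $i\ge1$, induction gives $R_V\lesssim r_{i-1}\lesssim\ell_{p(S_{i-1})}(\xi)$. Since $p(S_{i-1})\cap V\subset W_i$ by Corollary \ref{flag}, we get $R_V\lesssim R_{W_i}$.

\emph{Step 2: propagation.} Fix small radii $\delta_{-1}>\delta_0>\dots>\delta_n>0$. For small constants $c_i>0$ put
$$O_i=p^{-1}\{\dist(\cdot,\xi)<\delta_i,\ \ell_V>c_iR_V\text{ for all }V\in\cV\}.$$
On $S_{i-1}$ the condition on $\ell_V$ is empty if $p(S_{i-1})\subset V$. By \eqref{scales} we can therefore choose $c_d,c_{d-1},\dots,c_{-1}$, in this order, so that:
\begin{itemize}
\item $S_d\cap O_d$ contains a ball of $S_d$ about $y_d$ whose radius depends only on $\delta_n$;
\item for $0\le i\le d$, the set $S_{i-1}\cap O_i$ contains $y_{i-1}$ and $\Gamma_i$, and its $e^{-r_i/2}$-neighbourhood in $S_{i-1}$ lies in $O_{i-1}$.
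\end{itemize}

Let $\rho$ be a bounded potential of $\theta$ on the ball of radius $\delta_{-1}$ about $\xi$. By the choice of $\xi$, the psh function $f_{-1}=\psi+\rho-\psi(\xi)-C$ is non-positive on $O_{-1}$, and $f_{-1}(y_{-1})\ge-C'$. Define $f_i$ on $S_{i-1}\cap O_i$ inductively, by applying Lemma \ref{reg} to $f_{i-1}|_{S_{i-1}}$ with $r=r_i$.

If $f_{i-1}(y_{i-1})$ is bounded below, then so are $f_i(y_{i-1})$ and $f_i(y_i')$. The fibers of $p|_{S_{i-1}}$ have bounded degree. Taking hyperplane sections, we can join $y_i'$ to $y_i$ in $\Gamma_i$ by a chain of curves of bounded total degree. Lemma \ref{curve}, applied to $r_if_i/C$, shows that $f_i(y_i)$ is bounded below. By induction, $f_d(y_d)\ge-C$.

By the mean value inequality, $f_d$ has bounded $L^1$ norm on a fixed ball of $S_d$ about $y_d$. So $f_d(q_d)\ge-C$ at some point $q_d$ of this ball whose distance to the components of $\Y_0$ not containing $S_d$ is bounded below, independently of $C_0$. The last inequality of Lemma \ref{reg} now gives, for $i=d,\dots,0$, points $q_{i-1}\in S_{i-1}$ with $\dist(q_{i-1},q_i)\le e^{-r_i/2}$ and $f_{i-1}(q_{i-1})\ge-C$. In particular $\psi(q_{-1})\ge\psi(\xi)-C$.

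\emph{Step 3: comparison of masses.} On a polydisc of fixed size about $q_d$ we have $t=z_0\cdots z_d$ and $S_i=\{z_0=\dots=z_i=0\}$. For $C_0$ large, $q_{-1}$ is close to its center and satisfies $\tau_i\ge r_i/2$ for $i\le d$. By the maximum principle in $z_0,\dots,z_d$, there is a point $q$ with
$$\tau_0=r_0/2,\qquad\tau_i=r_i/2n\quad(1\le i\le d),\qquad\psi(q)\ge\psi(\xi)-C .$$
Let $X_{t'}$ be the fiber through $q$. Let $P$ be its part in the polydisc where $|\tau_i-r_i/2n|<r_i/4n$ for $1\le i\le d$. On $P$ we have $\tau_i\asymp r_i$ for $0\le i\le d$. The mean value inequality for $e^{\psi+\rho}$, in the coordinates $\log z_1,\dots,\log z_d,z_{d+1},\dots,z_n$, gives with \eqref{local}
$$e^{\psi(\xi)}\lesssim(r_1\cdots r_d)^{-1}\mu_{t'}(P)\lesssim(R_{W_1}\cdots R_{W_n})^{-1}\mu_{t'}(P).$$

On $P$ we have $\ell_{V_j}\gtrsim R_{V_j}$ for all $j$. Indeed, if $i$ is the first index with $p(S_i)\subset V_j$, then $\ell_{V_j}\gtrsim r_i\gtrsim R_{V_j}$ by \eqref{scales}. If there is no such index, \eqref{scales} gives $R_{V_j}\lesssim1$. On $X_{t'}$ we have $\ell_V\lesssim r_0\lesssim T$ for all $V$, so $|\psi_{t'}-\Phi|\le M+C$. Lemma \ref{mass} now yields
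$$e^M\prod_VR_V^{-1}\lesssim e^{\psi(\xi)}\lesssim M^n\prod_VR_V^{-1}.$$
Hence $M$ is bounded.
\end{proof}

\section{Applications and remarks}
\subsection{Potentials on stable varieties}
By \cite{So}, $\psi_t$ converges on the smooth locus of $\X_0$ to the potential $\psi_0$ of the Kähler-Einstein metric of $\X_0$. Theorem B passes to the limit.

\begin{cor}\label{stable}
On the smooth locus of $\X_0$,
$$\psi_0=-\sum_{j=1}^n\big(\log\ell_{V_j}+\log\ell_{W_j}\big)+O(1).$$
In particular, near an isolated non-klt point $\xi$ of $\X_0$ we have $\psi_0=-(n+d_{\{\xi\}})\log\lvert\log\dist(\cdot,\xi)\rvert+O(1)$.
\end{cor}

For smoothable stable varieties, this answers up to a bounded term the question on the growth of the potential raised in \cite{Ta}. We make no claim about stable varieties which are not smoothable.

\subsection{Examples}
The uniqueness statement in Theorem A identifies $u_Z$ whenever one can write down a solution with the right growth.

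\begin{ex}
Suppose that $\X$ is given by $t=z_0\cdots z_k$ at the generic point of the stratum $Z=\{z_0=\dots=z_k=0\}$. Then $\Sk_Z$ is an open simplex and $\Phi_Z=-2\sum_{i=0}^k\log x_i+O(1)$. The function $u_Z$ is pulled back from the convex solution of $k!\det D^2u=e^u$ which tends to $+\infty$ at the boundary. Up to normalization, this is the real Monge-Ampère equation appearing in \cite{Zh}. For $k=1$ we get $e^u=2\pi^2/\sin^2(\pi x)$.
\end{ex}

\begin{ex}
Let $n\ge2$, and suppose that $\X$ is locally $\{f(z_0,\dots,z_n)=t^{n+1}\}$, where $f$ is a non-singular form of degree $n+1$. Let $Z$ be the origin. Then $k_Z=n$ and $d_Z=1$, and $s=v_x(I_Z)$ identifies $\Sk_Z$ with $(0,1]$. For a convex decreasing function $u(s)$ with $u'(1)=0$, we have $\MA_Z(u)=n(n+1)(-u')^{n-1}u''\,ds$. Hence $L^n\mu_t\to e^{u(s)}ds$ near $\Sk_Z$, where $u$ is the strictly decreasing solution of
$$n(-u')^{n+1}=e^u-e^{u(1)},\qquad u(0^+)=+\infty .$$
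For $n=2$ this should be compared with the neck region in the gluing construction of \cite{FHJ}.
\end{ex}

\begin{rem}\label{basechange}
An arbitrary projective meromorphic degeneration acquires semi-stable reduction after a base change $t=t_1^e$. This induces a proper map of hybrid spaces, and $\log|t|^{-2}=e\log|t_1|^{-2}$. So $L^k\mu_t$ always converges away from the image of $\bigcup_{k_Z<k}\Sk_Z$, and its limit is $e^k$ times the push-forward of the measure in Theorem A.
\end{rem}

\end{document}
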